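\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Remark}[Lemma]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\vf}{\varphi}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}

\title{On totally invariant germs of finite holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\begin{abstract}
An analytic germ $Z$ is totally invariant under a finite map $F:(\C^n,0)\to(\C^n,0)$ if $F^{-1}(Z)=Z$. We determine all the totally invariant germs of superattracting finite maps, in every dimension and codimension. They are unions of coordinate subspaces, and one holomorphic coordinate system serves for all of them. No homogeneity of $F$ is assumed.

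The same conclusion holds for an arbitrary finite map that is superattracting in the directions normal to $Z$. Consequently, a radical ideal of $\C\{x_1,\dots,x_n\}$ admits a Frobenius-like endomorphism, as used by Singh and Walther, precisely when it is a square-free monomial ideal in some coordinates.

Finally, a superattracting finite germ with totally invariant critical set has an iterate conjugate to a power map.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
All the maps and sets in this paper are complex analytic germs at the origin of $\C^n$. Sets are reduced, and may be reducible or of mixed dimension. The letter $F$ denotes a finite holomorphic map $(\C^n,0)\to(\C^n,0)$.

\subsection{}
A germ $Z$ is {\it totally invariant} if $F^{-1}(Z)=Z$ as sets. The map is {\it superattracting} if $dF(0)$ is nilpotent. We study which singularities a totally invariant germ of such a map can have.

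\begin{Example}\label{ex:power}
Every union of coordinate subspaces is totally invariant under the power map $(x_1^{a_1},\dots,x_n^{a_n})$, $a_i\ge2$. Many other germs are mapped onto themselves, for instance the cusp $y^2=x^3$ under $(x^2,y^2)$. But the preimage of this cusp has a second branch.
\end{Example}

The problem appears in several areas.
\begin{itemize}
\item For homogeneous $F$ and $Z$ it is the classical linearity problem for endomorphisms of projective space. See \cite{FS,CL} for plane curves, \cite{CL,Beauville} for smooth hypersurfaces, and \cite{Horing} for surfaces in $\mathbb P^3$.
\item A totally invariant divisor of a polarized endomorphism of a projective manifold is log canonical \cite{BH14}. The recent paper \cite{BH26} studies the singularities of totally invariant hypersurfaces through the minimal exponent and the Milnor fibre.
\item Normal forms are known for many contracting germs whose generalized critical set is invariant and has normal crossings \cite{Favre,Ruggiero}. There the normal crossing property is an assumption.
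\item Singh and Walther \cite{SW} extend Frobenius arguments on local cohomology to ideals $I$ admitting a flat endomorphism $\vf$ whose iterated images generate ideals cofinal with the powers of $I$. Their main examples in characteristic zero are the square-free monomial ideals. One would like to know whether there are other radical ones.
\end{itemize}

\subsection{Motivation}
Averaging over the fibres of $F$ splits the pull-back of functions and of differential forms. This resembles a Frobenius splitting \cite{MR}, with totally invariant germs in the role of compatibly split subvarieties. For projective varieties the splitting on forms was exploited by Kawakami and Totaro \cite{KT}.

In the local problem there is no ample class and no grading, and the origin is the only periodic point. Moreover, the Frobenius map contracts the normal directions of every subvariety, while a superattracting germ need not.

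\begin{Example}\label{ex:normal}
Let $F(s,t_1,t_2)=(s^2,\ st_1+t_2^2,\ t_1^2)$. This map is finite, $dF(0)=0$, and the $s$-axis is totally invariant. Along this axis the differential of $t_1\circ F^k$ is $s^{2^k-1}dt_1$. So no iterate sends the ideal of the axis into its square.
\end{Example}

Hence the nilpotency of $dF(0)$ cannot simply be used at the generic point of a singular stratum. The main work is to transfer it there.

\subsection{Results}
\begin{itemize}
\item {\it Which germs can be totally invariant?}
\end{itemize}

\begin{Theorem}\label{thm:main}
Let $F:(\C^n,0)\to(\C^n,0)$ be finite and let $Z_1,\dots,Z_k$ be totally invariant germs. Assume one of the following:
\begin{enumerate}
\item[(A)] $dF(0)$ is nilpotent;
\item[(B)] for each $i$ and each function $u$ vanishing on $Z_i$, the differential of $u\circ F$ is zero at every point of $Z_i$.
\end{enumerate}
Then there are holomorphic coordinates in which every $Z_i$ is a union of coordinate subspaces.
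\end{Theorem}

In particular, all the branches are smooth, and the hypersurfaces have normal crossings. By Example \ref{ex:power} every coordinate arrangement occurs. For a hypersurface, (B) just says that $F$ is ramified along each branch. The two hypotheses are independent: consider Example \ref{ex:normal}, and the map $(x,y^2)$ with $Z=\{y=0\}$.

\begin{itemize}
\item {\it How many such germs are there?} A superattracting $F$ has at most $\binom nd$ irreducible totally invariant germs of dimension $d$, even if all the iterates of $F$ are allowed (Corollary \ref{cor:count}).
\item {\it Which ideals admit a substitute for Frobenius?} In $\C\{x_1,\dots,x_n\}$ the radical of such an ideal is monomial in suitable coordinates (Corollary \ref{cor:SW}).
\item {\it When is the critical set totally invariant?} For superattracting $F$ this forces an iterate to be conjugate to a power map (Corollary \ref{cor:crit}).
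\end{itemize}

The proof has two parts. In \S\ref{sec:irr} we show that a singular totally invariant branch carries an invariant divisorial valuation, and that (A) and (B) each exclude this. In \S\ref{sec:several} we treat the mutual position of the branches. The tool there is Lemma \ref{lem:key}, in which the Jacobian of a stratum cancels against its different.

\subsection{Conventions and notations}\label{sec:conv}
Put $\cO=\C\{x_1,\dots,x_n\}$, with maximal ideal $\m$. Let $\Omega=\bigoplus_p\Omega^p$ be the algebra of germs of holomorphic forms. We write $\vf=F^*$ and $\delta=\deg F$. The ideal of $Z$ is $I_Z$, and $\beta|_Z$ is the pull-back of a form to the smooth part of $Z$. A divisorial valuation is a positive integer multiple of the order along a prime divisor on a projective resolution.

The following standard facts are used.
\begin{enumerate}
\item[(F1)] The trace of a holomorphic form under a finite surjective map of manifolds is holomorphic. A holomorphic form of top degree on a dense Zariski open subset of $Z$ extends to a resolution of $Z$ iff it is locally square integrable on $Z$. See \cite{Griffiths}.
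\item[(F2)] For a finite map of smooth germs of equal dimension, with Jacobian $J$, the pairing $(a,b)\mapsto\mathrm{Tr}(ab/J)$ takes holomorphic values and is perfect \cite{SS}.
\item[(F3)] If $\pi:Y\to Z$ is a projective resolution and $L$ is a relatively nef line bundle, then $R^i\pi_*(\omega_Y\otimes L)=0$ for $i>0$ \cite{Nakayama}.
\item[(F4)] Let $(R,\n)$ be an excellent normal local domain and $v$ a divisorial valuation centred at $\n$. Then $v\le C\ord_\n$ on $R$ for some constant $C$ \cite{Izumi,HS}. The strict henselization of $R$ is again an excellent normal local domain \cite{Greco}.
\end{enumerate}

The hypotheses of Theorem \ref{thm:main} pass to the iterates of $F$, and we replace $F$ by an iterate whenever convenient. In this way {\it the branches of a totally invariant germ $Z$ become totally invariant.} Indeed, $F(Z)=Z$, so $F$ permutes the branches, and we may assume that it fixes each of them. Since $F$ is finite and open, every component of the preimage of a branch $Z'$ maps onto $Z'$. If such a component lies in a branch $Z''$, then $Z'\subset F(Z'')=Z''$, so $Z''=Z'$.

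\section{What does the trace preserve?}\label{sec:trace}
In this section $F$ is any finite germ. Let $T:\Omega\to\Omega$ be its trace divided by $\delta$. Thus
\[
T(1)=1,\qquad T(\alpha\wedge\vf\beta)=T(\alpha)\wedge\beta .
\]
For an irreducible totally invariant $Z$, let $T_Z$ be the trace of $F|_Z$ on meromorphic forms, divided by the degree of $F|_Z$.

\begin{Lemma}\label{lem:restrict}
One has $(T\beta)|_Z=T_Z(\beta|_Z)$ for all $\beta\in\Omega$.
\end{Lemma}
\begin{proof}
Choose a vector $\xi$ such that the image of the map $Z\times\C\ni(s,t)\mapsto s+t\xi$ is not contained in the discriminant of $F$. Near $(y,0)$, for a general $y\in Z$, this map meets the discriminant only when $t=0$.

Put $t=\tau^{\delta!}$. For $\tau\ne0$ the preimages of $s+t\xi$ are given by $\delta$ bounded holomorphic maps $\sigma_j(s,\tau)$. These extend to $\tau=0$, and the pull-back of $\delta\,T\beta$ to the $(s,\tau)$-space is $\sum_j\sigma_j^*\beta$.

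By total invariance each $\sigma_j(\cdot,0)$ is a local inverse of $F|_Z$. Each local inverse occurs $e$ times, where $e$ is the local degree of $F$ at a general point of $Z$. Restricting to $\tau=0$ and using $\delta=e\deg(F|_Z)$ gives the claim.
\end{proof}

\begin{Definition}
A {\it split module} is a finitely generated $\cO$-module $N$ with additive maps $\vf,T:N\to N$ such that, for $u\in\cO$ and $z\in N$,
\[
\vf(uz)=\vf(u)\vf(z),\qquad T(\vf(u)z)=uT(z),\qquad T(u\vf(z))=T(u)z .
\]
\end{Definition}

In particular $T\vf=\mathrm{id}$. The maps $\vf^k,T^k$ make $N$ a split module for $F^k$.

\begin{Example}\label{ex:K}
The module $\Omega$ is split. By Lemma \ref{lem:restrict}, so is $K_Z=\{\beta:\beta|_Z=0\}$ for every irreducible totally invariant $Z$. Sums and intersections of these submodules are split, and so is the quotient of one such module by another.
\end{Example}

\begin{Lemma}\label{lem:support}
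Let $N$ be a split module.
\begin{enumerate}
\item The support of $N$ is totally invariant.
\item Let $W$ be a totally invariant branch of $\Supp N$, with prime ideal $\p$ and function field $\kappa$. Then $\vf$ and $T$ extend to $N_\p$. If $a_1,\dots,a_D\in\cO$ give a basis of $\kappa$ over $\vf(\kappa)$, then every element of $N_\p$ has the form $\sum a_i\vf(z_i)$ with $z_i\in N_\p$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Put $S=\Supp N$. If $u$ annihilates $N$, then so do $T(u),\dots,T(u^\delta)$, by the third identity. Hence for $y\in S$ the first $\delta$ power sums of the values of $u$ on $F^{-1}(y)$, counted with multiplicities, are zero. So $u$ vanishes on this fibre, which proves $F^{-1}(S)\subset S$. The decreasing chain $F^{-k}(S)$ stabilizes. Applying the surjective map $F^k$ gives $F^{-1}(S)=S$.

(2) The only prime lying over $\p$ under $\vf$ is $\p$. Therefore inverting $\vf(\cO\setminus\p)$ is the same as localizing at $\p$, and both maps extend.

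Consider the map $N_\p^{D}\to N_\p$ given by $(z_i)\mapsto z=\sum a_i\vf(z_i)$. We have
\begin{equation}\label{eq:gram}
T(a_jz)=\sum_iT(a_ia_j)z_i .
\end{equation}
Modulo $\p$ the matrix $(T(a_ia_j))$ is a non-zero multiple of the trace form of $\kappa/\vf(\kappa)$, by Lemma \ref{lem:restrict}. So it is invertible over $\cO_\p$, and the map is injective. Let $\cO_\p$ act on the target through $\vf$. Then the map is linear, and both sides have the finite length $D\cdot\mathrm{length}(N_\p)$. Hence it is bijective.
\end{proof}

The next lemma connects the generic point of $W$ with the origin.

\begin{Lemma}\label{lem:key}
Let $N$ and $W$ be as in Lemma \ref{lem:support}(2). Suppose $W$ is smooth, and let $J$ be the Jacobian of $F|_W$ in some coordinates. Let $L$ be a finitely generated torsion-free $\cO_W$-module with a $\vf$-semilinear map $A:L\to L$, such that $A^k(L)\subset\m L$ for some $k$. Then every $\cO$-linear map $\rho:N\to L$ satisfying
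\[
\rho(\vf z)=J\cdot A\rho(z)\qquad(z\in N)
\]
is zero.
\end{Lemma}
\begin{proof}
Choose the $a_i$ to give a basis of the free module $\cO_W$ over $\vf(\cO_W)$. Let $b_j\in\kappa$ be the dual basis for $T_W$, and put $t_{ij}=T_W(a_ia_j)$. Then $a_i=\sum_j\vf(t_{ij})b_j$ on $W$. By (F2), $Jb_j\in\cO_W$.

Put $\Lambda=\rho(N)$, and extend $\rho$ and $A$ to $N_\p$ and $L\otimes\kappa$. Given $z\in N$, write $z=\sum a_i\vf(z_i)$ in $N_\p$. By \eqref{eq:gram} the elements
\[
\lambda_j=\sum_it_{ij}\rho(z_i)=\rho(T(a_jz))
\]
belong to $\Lambda$. On the other hand,
\[
\rho(z)=J\sum_ia_iA\rho(z_i)=\sum_j(Jb_j)A(\lambda_j).
\]
Thus $\Lambda\subset\cO_W\cdot A(\Lambda)$. Iterating, $\Lambda\subset\cO_W\cdot A^{kl}(L)\subset\m^lL$ for every $l$. Hence $\Lambda=0$.
\end{proof}

To treat the two cases of the theorem together, fix one of them. In case (A), call every totally invariant germ {\it admissible}. In case (B), use this name for the totally invariant germs satisfying the condition in (B). In both cases, {\it if $W$ is smooth and admissible then $dF(0)$ is nilpotent on $\C^n/T_0W$.}

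\begin{Lemma}\label{lem:inherit}
Let $Z_1,\dots,Z_k$ be admissible, and let $W$ be irreducible and totally invariant. Suppose that every vector field tangent to all the $Z_i$ is tangent to $W$. Then $W$ is admissible.
\end{Lemma}
\begin{proof}
Only case (B) needs a proof. For a vector field $\theta$ and $a\in\cO$, the formula $u\mapsto T(a\,\theta(\vf u))$ defines a derivation of $\cO$. It preserves each $I_{Z_i}$: indeed $\theta(\vf I_{Z_i})\subset I_{Z_i}$ by (B), and $T(I_{Z_i})\subset I_{Z_i}$ by total invariance. So it preserves $I_W$.

Thus for $u\in I_W$ we have $T_W(a\,\theta(\vf u))=0$ for all $a$. The trace form is non-degenerate, so $\theta(\vf u)$ vanishes on $W$. This holds for every $\theta$, as required.
\end{proof}

The lemma applies to the branches of any analytic set that is preserved by the local automorphisms of $(\C^n;Z_1,\dots,Z_k)$. All the loci considered below are of this kind.

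\section{Irreducible germs}\label{sec:irr}
Let $Z$ be irreducible of dimension $d\ge1$, and let $(R,\n)$ be the normalization of $\cO_Z$. Denote by $G$ the module of $d$-forms on $Z$ that extend holomorphically to a resolution. Let $B\subset G$ be the image of $\Omega^d$, and put
\[
M=G/B .
\]
The support of $M$ lies in the singular locus of $Z$.

\subsection{A criterion for smoothness}
The proof uses the Skoda complex, cf.\ \cite[\S9.6]{Lazarsfeld}. No map is involved.

\begin{Lemma}\label{lem:smooth}
If $M=0$ then $Z$ is smooth.
\end{Lemma}
\begin{proof}
Take a projective resolution $\pi:Y\to Z$ with $\m\cO_Y=\cO_Y(-E)$, where $E=\sum e_iE_i$. Let $G_j$ be the stalk of $\pi_*\omega_Y(-jE)$ at the origin. Each form $dx_{i_1}\wedge\dots\wedge dx_{i_d}$ vanishes along $E_i$ to order at least $de_i-1$. As $G=B$, we obtain
\[
G_0=G_1=\dots=G_{d-1}=G,\qquad \n G\subset G_d .
\]

Since $\dim\pi^{-1}(0)=d-1$, a general system $\ell=(\ell_1,\dots,\ell_d)$ of linear forms generates $\cO_Y(-E)$ near $\pi^{-1}(0)$. It gives an exact Koszul complex
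\[
0\to\omega_Y\to\omega_Y(-E)^{\oplus d}\to\dots\to\omega_Y(-(d-1)E)^{\oplus d}\to\omega_Y(-dE)\to0 .
\]
By (F3) its direct image is exact. So $\ell$ is a regular sequence on $G$, and $(\ell)G=G_d$. In particular $G$ is a finite free module over $P=\C\{\ell_1,\dots,\ell_d\}$.

The module $\Hom_P(R,P)$ consists of the $d$-forms holomorphic on the smooth part of the normalization. It contains $G$ and agrees with $G$ outside codimension two. Since $G$ is free, the two modules coincide. The normal ring $R$ is reflexive over $P$, hence it is free as well, and
\[
G/(\ell)G=\Hom_\C(R/(\ell)R,\C).
\]
This is a faithful module over $R/(\ell)R$, and it is killed by $\n$. Therefore $\n=(\ell)R$, and $R=P$ by Nakayama's lemma. Finally, $P\subset\cO_Z\subset R$.
\end{proof}

\subsection{An invariant valuation}
The action of $F$ on valuations is a familiar tool in dimension two \cite{FJ}. Here it is applied at the generic point of $\Supp M$. The next statement holds for every finite germ $F$.

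\begin{Proposition}\label{prop:val}
Suppose $Z$ is singular and totally invariant. Let $W$ be a branch of the non-empty germ $\Supp M$. After passing to an iterate, $W$ is totally invariant and:
\begin{enumerate}
\item there is a divisorial valuation $w$ on $Z$, with centre $W$, such that $w\circ\vf=w$;
\item if $\q\subset R$ is the centre of $w$ on the normalization, then $\q$ is the only prime lying over $\q$ under $\vf$, and $\vf(\q)R_\q=\q R_\q$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Pull-back and trace preserve square integrability, so they preserve $G$. They preserve $B$ by Lemma \ref{lem:restrict}. Thus $M$ is a split module, and it is non-zero by Lemma \ref{lem:smooth}. By Lemma \ref{lem:support} we may assume that $W$ is totally invariant. Let $\p\subset\cO_Z$ be its ideal. As $T\vf=\mathrm{id}$, the map $\vf$ is injective on $M_\p$.

(1) For $v=b\ord_E$ and $0\ne\alpha\in G$, put $a_v(\alpha)=b(1+\ord_E\alpha)$. If $v$ is divisorial with centre $W$, then so is $v\circ\vf$. The ramification formula at the generic point of $E$ gives
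\begin{equation}\label{eq:ram}
a_v(\vf\alpha)=a_{v\circ\vf}(\alpha).
\end{equation}
Also $(v\circ\vf)(\p)\ge v(\p)$, because $\vf(\p)\subset\p$.

Fix a log resolution $Y$ of $\p$. Let $E_1,\dots,E_s$ be those components of the divisor of $\p$ that dominate $W$, with multiplicities $e_i$. Define
\[
c(\alpha)=\min_i\frac{1+\ord_{E_i}\alpha}{e_i}>0 .
\]
Let $v$ have centre $W$ and log discrepancy $A_Y(v)$ on $Y$. Since $\operatorname{div}_Y\alpha\ge\sum(c(\alpha)e_i-1)E_i$, we have
\begin{equation}\label{eq:lc}
a_v(\alpha)\ \ge\ \Big(A_Y(v)-\sum v(E_i)\Big)+c(\alpha)v(\p)\ \ge\ c(\alpha)v(\p).
\end{equation}
The bracket is the log discrepancy of the simple normal crossing pair $(Y,\sum E_i)$. So if $a_v(\alpha)=c(\alpha)v(\p)$, then $v$ is monomial at the generic point of a stratum of $\sum E_i$.

By \eqref{eq:ram} and \eqref{eq:lc}, the sequence $c(\vf^k\alpha)$ is non-decreasing. It takes values in a discrete set. We claim that it is bounded if $\alpha\notin B_\p$. The module $\bigoplus_lH^0(Y,\p^l\omega_Y)$ is finite over the Rees algebra of $\p$. Hence, given $j$, all the forms with sufficiently large $c$ lie in $\p^jG_\p$. For large $j$ this submodule lies in $B_\p$, since $M_\p$ has finite length. But $\vf^k\alpha\notin B_\p$, which proves the claim.

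Replacing such an $\alpha$ by a suitable pull-back, we get $c(\vf^k\alpha)=c$ for all $k\ge0$. One of the valuations $v=\ord_{E_i}$ attains the minimum defining $c(\vf^k\alpha)$ for infinitely many $k$. For these $k$ the valuation $v_k=v\circ\vf^k$ satisfies
\[
c\,v(\p)=a_{v_k}(\alpha)\ge c\,v_k(\p)\ge c\,v(\p).
\]
So $v_k$ is monomial, and its non-negative integer weights satisfy $\sum_j e_jv_k(E_j)=v(\p)$. There are only finitely many such valuations. Therefore $v_k=v_l$ for some $k<l$, and $w=v_k$ is fixed by $\vf^{l-k}$.

(2) The map $\vf$ extends to a finite injective endomorphism of $R$. The primes of $R$ over $\p$ form a finite set. It equals its own preimage under the surjective map $\operatorname{Spec}\vf$, so it is permuted by this map. Since $\vf^{-1}(\q)=\q$, the first assertion follows.

Let $\kappa$ be the residue field of $\q$. Let $S$ be a strict henselization of $R_\q$, with residue field $\bar\kappa$ and maximal ideal $\q S$. As $\kappa$ is finite over $\vf(\kappa)$, the map $\vf$ extends to an automorphism of $\bar\kappa$. It then extends to a local endomorphism of $S$, which is injective because the domain $S$ is algebraic over $R$.

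Write $w=b\ord_E$. The extensions of $w$ that dominate $S$ correspond to the components of $E\times_\kappa\bar\kappa$. They are divisorial and finite in number. Composition with $\vf$ maps this finite set to itself. After passing to an iterate, one of them, $\bar w$, is fixed.

Put $\mathfrak a_j=\{u\in S:\bar w(u)\ge j\}$. Then $\vf$ induces an injective endomorphism of the Artinian local ring $S/\mathfrak a_j$. It is bijective on the residue field, so it is bijective by comparison of lengths. By (F4), $\mathfrak a_j\subset\q^2S$ for large $j$. Hence $\q S=\vf(\q)S+\q^2S$. Nakayama's lemma and faithful flatness give $\q R_\q=\vf(\q)R_\q$.
\end{proof}

\subsection{Smoothness of the branches}
\begin{Theorem}\label{thm:irr}
Every irreducible admissible germ is smooth.
\end{Theorem}
\begin{proof}
Suppose $Z$ is singular. Take $W$, $w$ and $\q$ from Proposition \ref{prop:val}, and let $\p\subset\cO_Z$ be the ideal of $W$. Note that $W\ne Z$, so $0<w(\p)<\infty$.

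{\it Case} (B). By Lemma \ref{lem:inherit}, $W$ is admissible. Hence $\vf(\p)\subset\p^2$ at the generic point of $W$. This gives $w(\p)=w(\vf\p)\ge2w(\p)$, which is impossible.

{\it Case} (A). There is a constant $C$ with
\begin{equation}\label{eq:izumi}
w(a)\le C\ord_\n(a)\qquad(a\in R).
\end{equation}
Indeed, write $w=b\ord_E$ on a resolution and take a point $\xi\in E$ over the origin. Then $\ord_E\le\ord_\xi$ on $R$, and (F4) applies to $\ord_\xi$.

Fix $0\ne u\in\q$. For $k\ge1$ consider its characteristic equation over the subfield $\vf^k(\Frac R)$:
\begin{equation}\label{eq:char}
u^D+\vf^k(c_1)u^{D-1}+\dots+\vf^k(c_D)=0 .
\end{equation}
Here $c_i\in R$, since $R$ is normal. Let $w'$ be any valuation of $\Frac R$, with rational values, such that $w'\circ\vf^k=w$. By Proposition \ref{prop:val}(2) its centre is $\q$, and
\[
w'(u)\ge w'(\q)=w'(\vf^k\q)=w(\q)\ge1 .
\]
Thus, after extending $w$ to a splitting field, all the roots of the characteristic polynomial have value at least $1$. So $w(c_i)\ge i$, and $\ord_\n(c_i)\ge i/C$ by \eqref{eq:izumi}.

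Now fix a divisorial valuation $v$ centred at $\n$. From \eqref{eq:char},
\[
v(u)\ \ge\ \min_i\frac{v(\vf^kc_i)}{i}\ \ge\ \frac{v(\vf^k\n)}{C}.
\]
By (A), $\vf^n(\m)\subset\m^2$. Also a power of $\n$ lies in $\m R$. Hence the right hand side tends to infinity with $k$, while the left hand side is fixed. This is a contradiction.
\end{proof}

\section{Several branches}\label{sec:several}
We use the modules $K_Z$ of Example \ref{ex:K}. For smooth $Z$ one has $K_Z=I_Z\Omega+dI_Z\wedge\Omega$.

\subsection{The case of two germs}
\begin{Proposition}\label{prop:clean}
Let $Z_1,Z_2$ be smooth and admissible. Then the germ $X$ defined by the ideal $I_{Z_1}+I_{Z_2}$ is reduced, smooth and admissible.
\end{Proposition}
\begin{proof}
For $x\in X$ let $E_x=T_xZ_1\cap T_xZ_2$ be the Zariski tangent space, and put $e=\dim E_0$. The module
\[
N=\Omega^e/(K^e_{Z_1}+K^e_{Z_2})
\]
is split. Its fibre at $x$ is $\bigwedge^eE_x^*$, so $N\ne0$.

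Let $W$ be a branch of its support. After passing to an iterate, $W$ is admissible by Lemmas \ref{lem:support} and \ref{lem:inherit}. So it is smooth by Theorem \ref{thm:irr}. Let $s_1,\dots,s_r$ be coordinates on $W$. Along $W$ we have $\dim E_x\ge e$, and the opposite inequality holds by semicontinuity. Thus the $E_x$ form a vector bundle $E\supset TW$ of rank $e$, and $dF$ maps $E_x$ to $E_{F(x)}$.

Suppose $r<e$. Let $L$ be the module of sections of $\bigwedge^{e-r}(E/TW)^*$, and let $A$ be the pull-back by $dF$. Since $dF(0)$ is nilpotent on $E_0/T_0W\ne0$, we have $A(L)\subset\m L$. Contraction with $\partial_{s_1}\wedge\dots\wedge\partial_{s_r}$ defines a surjection $\rho:N\to L$. The chain rule gives $\rho\vf=JA\rho$. This contradicts Lemma \ref{lem:key}.

So $r=e$. The dimension of $X$ equals its embedding dimension, hence its local ring is regular. It is totally invariant as an intersection of totally invariant germs, and admissible by Lemma \ref{lem:inherit}.
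\end{proof}

\subsection{Preparations for the induction}\label{sec:prep}
In this subsection there is no map. Let $\cA$ be a finite family of smooth germs, closed under scheme-theoretic intersections. Call $\cA$ {\it coordinate at $x$} if its members through $x$ are coordinate subspaces in some chart centred at $x$.

Let $Z$ be a maximal member, and put $\cA'=\cA\setminus\{Z\}$. The family $\cA'$ is closed under intersections, and $Z\cap Y\in\cA'$ for all $Y\in\cA'$. Assume that $\cA'$ is non-empty and consists of coordinate subspaces. For $x\in Z$ put
\[
P_x=\sum_{x\in Y\in\cA'}T_xY,\qquad Q_x=\sum_{x\in Y\in\cA'}T_x(Z\cap Y),\qquad E_x=T_xZ\cap P_x .
\]
Then $Q_x\subset E_x$, and both $P_x$ and $Q_x$ are coordinate subspaces. Consider the module
\begin{equation}\label{eq:N}
N=\Big(\bigcap_{Y\in\cA'}K_{Z\cap Y}\Big)\Big/\Big(K_Z+\bigcap_{Y\in\cA'}K_Y\Big).
\end{equation}
It is graded by the degree of forms and supported in $Z$. The same formula defines a coherent sheaf near the origin.

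\begin{Lemma}\label{lem:linear}
For $x\in Z$ the following are equivalent:
{\rm(i)} $E_x=Q_x$; {\rm(ii)} $\cA$ is coordinate at $x$; {\rm(iii)} $N_x=0$.
\end{Lemma}
\begin{proof}
Move $x$ to the origin, and discard the members not passing through it.

(i)$\Rightarrow$(ii). A complement of $Q_x$ in $T_xZ$ meets $P_x$ trivially. After a linear change that is the identity on $P_x$, the space $H=T_xZ$ becomes a coordinate subspace. Split the coordinates as $(x',x'')$, so that $H=\{x''=0\}$ and $Z=\{x''=\psi(x')\}$.

For $Y\in\cA'$, the germ $Z\cap Y$ is smooth with tangent space $H\cap Y$. The projection to $H$ maps it into $H\cap Y$, hence onto $H\cap Y$. So $\psi$ maps $H\cap Y$ into $Y$. Therefore the change $(x',x'')\mapsto(x',x''-\psi(x'))$ preserves every $Y$ and takes $Z$ to $H$.

(ii)$\Rightarrow$(iii). In adapted coordinates, membership in each submodule in \eqref{eq:N} is tested term by term on the monomial forms $x^adx_I$. Such a form restricts non-trivially to a coordinate subspace iff all its variables are coordinates of that subspace. So if it is non-zero on $Z$ and on some $Y$, it is non-zero on $Z\cap Y$.

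(iii)$\Rightarrow$(i). Suppose a linear function $u$ vanishes on $Q_x$ but not on $E_x$. Then $du$ lies in the numerator of \eqref{eq:N}. It does not lie in the denominator, since the value at $x$ of every $1$-form in the denominator annihilates $E_x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Pass to an iterate for which the branches of the $Z_i$ are totally invariant. They are admissible by Lemma \ref{lem:inherit} and smooth by Theorem \ref{thm:irr}. By Proposition \ref{prop:clean}, their intersections form a finite family of smooth admissible germs, closed under scheme-theoretic intersections. We prove, by induction on the number of members, that every such family $\cA$ is coordinate at the origin.

This is clear for one member. By induction we may assume that we are in the situation of \S\ref{sec:prep}. The module $N$ of \eqref{eq:N} is split. By Lemma \ref{lem:linear} it suffices to show that $N=0$.

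Suppose not, and let $W$ be a branch of $\Supp N$. As before, after passing to an iterate $W$ is admissible and smooth. Choose coordinates $s_1,\dots,s_r$ on $W$, and extend them to functions on $\C^n$. Let $\cA_W$ consist of the members of $\cA'$ containing $W$. At a general point $x\in W$ we have $E_x\neq Q_x$, so $\cA_W$ is non-empty. At such points $P_x$ and $Q_x$ are the constant subspaces
\[
P=\sum_{Y\in\cA_W}Y,\qquad Q=\sum_{Y\in\cA_W}(Z\cap Y).
\]
We now construct the data of Lemma \ref{lem:key}.

\smallskip
$\bullet$ {\it The module $L$.} Let $L_0$ be the module of sections of the conormal bundle of $W$. Let $L_1\subset L_0$ consist of the sections annihilating $Q$. Let $L_2\subset L_1$ consist of those annihilating $E_x$ at general points $x\in W$. Then $L=L_1/L_2$ is torsion-free.

The operator $(A\xi)_x=\xi_{F(x)}\circ dF_x$ preserves $L_0$, $L_1$ and $L_2$, because $F$ preserves $W$ and all the members of $\cA$. It is nilpotent on $L_0/\m L_0$. So for every $j$ some power of $A$ maps $L_0$ into $\m^jL_0$. By the Artin--Rees lemma, some power maps $L_1$ into $\m L_1$. Thus $A^k(L)\subset\m L$ for some $k$.

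\smallskip
$\bullet$ {\it The map $\rho$.} To an $(r+1)$-form $\beta$ in the numerator of \eqref{eq:N}, associate the covector field along $W$ given by
\[
\nu\longmapsto\beta(\partial_{s_1},\dots,\partial_{s_r},\nu).
\]
It annihilates $T(Z\cap Y)$ for each $Y\in\cA_W$, since $W\subset Z\cap Y$. Being linear in $\nu$, it lies in $L_1$. For the same reason it annihilates $TZ$ if $\beta\in K_Z$, and it annihilates $P$ if $\beta\in\bigcap K_Y$. In both cases it lies in $L_2$.

We obtain an $\cO$-linear map $\rho:N\to L$, defined to be zero in the other degrees. By the chain rule, $\rho\vf=JA\rho$.

\smallskip
$\bullet$ {\it The map $\rho$ is non-zero.} Choose a linear function $u$ vanishing on $Q$ but not on $E_x$ for general $x\in W$. Choose $h\notin I_W$ vanishing on all the members of $\cA'\setminus\cA_W$. The form
\[
\beta=h\,ds_1\wedge\dots\wedge ds_r\wedge du
\]
lies in the numerator of \eqref{eq:N}. Its covector field is $h\,du$, which is not in $L_2$.

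\smallskip
This contradicts Lemma \ref{lem:key}. Hence $N=0$, and the theorem is proved.\qed

\begin{Remark}
The assumptions cannot be removed.

(1) Without (A) or (B), arbitrary singularities occur. If $F(x,y)=(x,y^2)$ with $x\in\C^{n-1}$, then $Z_0\times\C$ is totally invariant for every germ $Z_0\subset\C^{n-1}$.

(2) Finiteness is needed. Put $g=y^2-x^3$ and $F=(g^2x,g^3y)$. This dominant map has $dF(0)=0$ and $g\circ F=g^7$. So the cusp is totally invariant, and both (A) and (B) hold.

(3) Forward invariance is not enough, by Example \ref{ex:power}. The analogue in characteristic $p$ fails for the map $(x_1^p,\dots,x_n^p)$, under which every subvariety defined over $\mathbb F_p$ is totally invariant.
\end{Remark}

\section{Some consequences}
\subsection{The number of totally invariant germs}
\begin{Corollary}\label{cor:count}
Let $F$ be finite and superattracting. There is one coordinate system in which every germ that is totally invariant under some iterate of $F$ is a union of coordinate subspaces. At most $\binom nd$ such germs are irreducible of dimension $d$, and this bound is attained.
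\end{Corollary}
\begin{proof}
Any finite set of such irreducible germs is totally invariant under a common iterate. By Theorem \ref{thm:main} it has at most $\binom nd$ members of dimension $d$. So the set of all of them is finite, and the theorem applies to it. Power maps attain the bound.
\end{proof}

\subsection{Frobenius-like endomorphisms}
\begin{Corollary}\label{cor:SW}
Let $I\subset\m$ be an ideal of $\cO$. Suppose that for some flat local $\C$-algebra endomorphism $\vf$ of $\cO$, the ideals $\vf^t(I)\cO$ are cofinal with the powers of $I$. Then in suitable coordinates $\sqrt I$ is generated by square-free monomials. Conversely, every ideal with such a radical admits such an endomorphism.
\end{Corollary}
\begin{proof}
A flat local endomorphism has a zero-dimensional closed fibre, so $\vf=F^*$ with $F$ finite. Let $Z$ be the zero set of $I$, and choose $k$ with $I_Z^k\subset I$. There are $t$ and $l$ with
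\[
I^l\subset\vf^t(I)\cO\subset I^{2k}.
\]
So $Z$ is totally invariant under $F^t$. For $u\in I_Z$ the function $(\vf^tu)^k$ has order at least $2k$ at each point of $Z$. Hence $\vf^tu$ has order at least $2$ there, and Theorem \ref{thm:main}(B) applies.

For the converse take $\vf(x_i)=x_i^2$. The ideals $\vf^t(I_Z)\cO$ are cofinal with the powers of the monomial ideal $I_Z$. Since $I_Z^k\subset I\subset I_Z$, the same holds for $I$.
\end{proof}

\subsection{Totally invariant critical sets}
\begin{Corollary}\label{cor:crit}
Let $F$ be finite and superattracting, with totally invariant critical set. Then some iterate of $F$ is holomorphically conjugate to $(x_1^{a_1},\dots,x_n^{a_n})$, with all $a_i\ge2$.
\end{Corollary}
\begin{proof}
By the theorem, the critical set is $\{x_1\cdots x_k=0\}$ in some coordinates. The rest is the usual argument for rigid germs, cf.\ \cite{Favre,Ruggiero}. After passing to an iterate, $F_i=u_ix_i^{a_i}$ for $i\le k$, with units $u_i$.

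Let $\Delta$ be the determinant of $F^*$ in the basis
\[
\frac{dx_1}{x_1},\dots,\frac{dx_k}{x_k},\ dx_{k+1},\dots,dx_n .
\]
The Jacobian of $F$ is $\Delta\prod_{i\le k}u_ix_i^{a_i-1}$. Since $F$ is finite, its order along $\{x_i=0\}$ is exactly $a_i-1$, and it has no other zeros. So $\Delta$ is a unit.

At the origin the matrix is block triangular, and
\[
\Delta(0)=a_1\cdots a_k\cdot\det\big(dF(0)|_{\{x_1=\dots=x_k=0\}}\big).
\]
Nilpotency forces $k=n$ and $a_i\ge2$. The series
\[
h_i=\sum_{j\ge0}a_i^{-j-1}(\log u_i)\circ F^j
\]
converges on a small forward invariant neighbourhood of the origin. The coordinates $y_i=x_ie^{h_i}$ satisfy $y_i\circ F=y_i^{a_i}$.
\end{proof}

\subsection{Some open questions}
\begin{itemize}
\item For an arbitrary finite germ, Proposition \ref{prop:val} shows that a singular totally invariant branch contains a proper totally invariant subvariety along which the normalized map is generically unramified. We have not classified these branches. Is each of them formally a product of a smooth germ and a germ on which $F$ induces an automorphism?
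\item Does Theorem \ref{thm:main} hold for formal germs in characteristic $p$ when the degree of $F$ is prime to $p$? Section \ref{sec:irr} uses resolution of singularities and relative vanishing.
\end{itemize}

\begin{thebibliography}{Mehta-Ramanathan85}
\bibitem[Beauville01]{Beauville} A.~Beauville, {\it Endomorphisms of hypersurfaces and other manifolds.} Internat. Math. Res. Notices (2001), no.~1, 53--58.
\bibitem[Broustet-H\"oring14]{BH14} A.~Broustet, A.~H\"oring, {\it Singularities of varieties admitting an endomorphism.} Math. Ann. 360 (2014), 439--456.
\bibitem[Broustet-H\"oring26]{BH26} A.~Broustet, A.~H\"oring, {\it Singularities of totally invariant hypersurfaces of endomorphisms.} arXiv:2609.08633.
\bibitem[Cerveau-Lins Neto00]{CL} D.~Cerveau, A.~Lins Neto, {\it Hypersurfaces exceptionnelles des endomorphismes de $\mathbb{CP}(n)$.} Bol. Soc. Brasil. Mat. 31 (2000), 155--161.
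\bibitem[Favre00]{Favre} C.~Favre, {\it Classification of 2-dimensional contracting rigid germs and Kato surfaces: I.} J. Math. Pures Appl. 79 (2000), 475--514.
\bibitem[Favre-Jonsson07]{FJ} C.~Favre, M.~Jonsson, {\it Eigenvaluations.} Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 309--349.
\bibitem[Forn\ae ss-Sibony94]{FS} J.E.~Forn\ae ss, N.~Sibony, {\it Complex dynamics in higher dimension. I.} Ast\'erisque 222 (1994), 201--231.
\bibitem[Greco76]{Greco} S.~Greco, {\it Two theorems on excellent rings.} Nagoya Math. J. 60 (1976), 139--149.
\bibitem[Griffiths76]{Griffiths} P.~Griffiths, {\it Variations on a theorem of Abel.} Invent. Math. 35 (1976), 321--390.
\bibitem[H\"oring17]{Horing} A.~H\"oring, {\it Totally invariant divisors of endomorphisms of projective spaces.} Manuscripta Math. 153 (2017), 173--182.
\bibitem[H\"ubl-Swanson01]{HS} R.~H\"ubl, I.~Swanson, {\it Discrete valuations centered on local domains.} J. Pure Appl. Algebra 161 (2001), 145--166.
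\bibitem[Izumi85]{Izumi} S.~Izumi, {\it A measure of integrity for local analytic algebras.} Publ. Res. Inst. Math. Sci. 21 (1985), 719--735.
\bibitem[Kawakami-Totaro25]{KT} T.~Kawakami, B.~Totaro, {\it Endomorphisms of varieties and Bott vanishing.} J. Algebraic Geom. 34 (2025).
\bibitem[Lazarsfeld-book]{Lazarsfeld} R.~Lazarsfeld, {\it Positivity in algebraic geometry. II.} Springer, 2004.
\bibitem[Mehta-Ramanathan85]{MR} V.B.~Mehta, A.~Ramanathan, {\it Frobenius splitting and cohomology vanishing for Schubert varieties.} Ann. of Math. 122 (1985), 27--40.
\bibitem[Nakayama87]{Nakayama} N.~Nakayama, {\it The lower semi-continuity of the plurigenera of complex varieties.} Adv. Stud. Pure Math. 10 (1987), 551--590.
\bibitem[Ruggiero13]{Ruggiero} M.~Ruggiero, {\it Contracting rigid germs in higher dimensions.} Ann. Inst. Fourier 63 (2013), 1913--1950.
\bibitem[Scheja-Storch75]{SS} G.~Scheja, U.~Storch, {\it \"Uber Spurfunktionen bei vollst\"andigen Durchschnitten.} J. Reine Angew. Math. 278/279 (1975), 174--190.
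\bibitem[Singh-Walther07]{SW} A.K.~Singh, U.~Walther, {\it Local cohomology and pure morphisms.} Illinois J. Math. 51 (2007), 287--298.
\end{thebibliography}
\end{document}
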